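# Tautological relations on powers of the universal curve

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathcal C_g^n$ be the $n$-th fibre power of the universal curve over the moduli space $\mathcal M_g$. The diagonals, the cotangent classes $\psi_i$ and the classes $\kappa_a$ generate the *tautological subring* of its rational Chow ring. Blowing up the diagonals gives the space $\mathcal M_{g,n}^{\rm rt}$ of curves with rational tails, an open subset of $\overline{\mathcal M}_{g,n}$, and these spaces have tautological rings as well.

Extending the Faber–Zagier relations on $\mathcal M_g$, Pixton [P] proposed a system of relations in all these rings. They were proved in cohomology by Pandharipande, Pixton and Zvonkine [PPZ], and in the Chow ring by Janda [Ja]. *Pixton's conjecture* asserts that there are no others. It has versions for stable curves, for curves of compact type and for rational tails; see [CLS] and [PTY] for the last two. The recent preprint [Q] gives a combination of boundary strata of $\overline{\mathcal M}_{4,27}$ which vanishes in cohomology and is not a Pixton relation, but its vanishing in the Chow ring is conditional on the Bloch–Beilinson conjecture. We show unconditionally that there are further relations in the Chow ring, and that they occur already for smooth curves.

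**Theorem.** *Let $g\ge 772$ and $N=16(g-1)^2+4$. There is a tautological relation in $CH^{16N}(\mathcal C_g^{24N})$ with the following properties.*

a) *It cannot be deduced, by products, pull back and push down under the projections, from relations on the spaces $\mathcal C_g^m$ which are invariant under all permutations of the $m$ points.*

b) *For every $n\ge 24N$, its pull back to $\mathcal M^{\rm rt}_{g,n}$ is not a Pixton relation.*

Thus Pixton's conjecture for rational tails is false in the Chow ring, and *a fortiori* in cohomology. We do not settle the conjecture for the Chow ring of $\overline{\mathcal M}_{g,n}$, nor for $\mathcal M_g$ itself; see (5.4).

The proof compares two orders of nilpotence. In §1 we evaluate tautological classes in a Frobenius algebra which imitates the cohomology of a family of curves, and we find there a class whose order of nilpotence grows like $g^3$. In §2 we check that Pixton's relations hold in this algebra. In §3 and §4 we obtain, from the curves lying on the surface $C\times C$, a relation which would force that order to be $O(g^2)$. The theorem follows in §5.

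The link between tautological classes and the Johnson homomorphism which underlies §1 is due to Kawazumi and Morita [KM]; for surface bundles over tori in this context see [CF]. The localization of §3 is a version for surfaces of the argument by which Pandharipande and Pixton proved the Faber–Zagier relations [PP], and the series of Lemma 4.4 is essentially theirs. Localization was used to produce relations on families of K3 surfaces in [MOP].

## 1. Tautological classes and Frobenius algebras

**(1.1)** We work over $\mathbf C$, and take Chow groups and cohomology with rational coefficients. Fix $g\ge3$. Let $T_n$ be the graded $\mathbf Q$-algebra generated by symbols $\Delta_{ij}=\Delta_{ji}$ and $\psi_i$ (for $i\ne j$ in $[1,n]$) and $\kappa_a$ (for $a\geq1$), subject to
$$\Delta_{ij}\Delta_{ik}=\Delta_{ij}\Delta_{jk},\qquad \Delta_{ij}\psi_i=\Delta_{ij}\psi_j,\qquad \Delta_{ij}^2=-\Delta_{ij}\psi_i .$$
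We have a pull back $T_{n-1}\to T_n$. We also have a $T_{n-1}$-linear push down $T_n\to T_{n-1}$, which sends $\Delta_{in}$ to $1$ and $\psi_n^{a}$ to $\kappa_{a-1}$, with $\kappa_0=2g-2$ and $\kappa_{-1}=0$.

A *relation* is an element of the kernel of $T_n\to CH(\mathcal C_g^n)$. A *cohomological relation* is an element of the kernel of $T_n\to H^*(\mathcal C_g^n)$. For fixed $n$ and in a fixed degree there are no nonzero cohomological relations when $g$ is large [L].

**(1.2)** Let $\Lambda$ be a graded-commutative $\mathbf Q$-algebra, and $E$ a graded-commutative $\Lambda$-algebra, free of finite rank. Suppose given a $\Lambda$-linear form $\int:E\to\Lambda$ of degree $-2$ such that the pairing $\int xy$ is perfect. We write $E^n$ for the $n$-th tensor power of $E$ over $\Lambda$, and again $\int$ for the induced form on $E^n$.

The element $\delta\in E^2$ dual to the pairing is symmetric, and satisfies $(x\otimes1)\delta=(1\otimes x)\delta$ and $(1\otimes\int)\delta=1$. Let $-\psi\in E$ be its image under multiplication. If $\int1=0$ and $\int\psi=2g-2$, the assignments
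$$\Delta_{ij}\mapsto\delta_{ij},\qquad \psi_i\mapsto \psi\ \text{ in the $i$-th factor},\qquad \kappa_a\mapsto\textstyle\int\psi^{a+1}$$define ring homomorphisms ${\rm ev}:T_n\to E^n$. They commute with permutations, pull back and push down.

For instance, let $X\to Y$ be an oriented topological bundle of surfaces of genus $g$ to which the Leray–Hirsch theorem applies, and take $\Lambda=H^*(Y)$, $E=H^*(X)$. Then ev is the usual map to the cohomology of the fibre powers of $X$. It factors through $H^*(\mathcal C_g^n)$, so it kills all cohomological relations.

**(1.3)** We now define the algebra that we will use. Let $\Lambda$ be the exterior algebra on generators $e_I$ of degree $1$, indexed by the $3$-element subsets $I$ of $[1,g]$. We extend this notation to a symbol $e_{ijk}$ which is alternating in its indices. Let $E$ be the free $\Lambda$-module with basis $1$ in degree $0$, the elements $a_1,\dots,a_g,b_1,\dots,b_g$ in degree $1$, and $o$ in degree $2$. Put
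$$a_ib_j=\delta_{ij}\,o,\qquad a_ia_j=\sum_k e_{ijk}b_k,\qquad b_ib_j=a_io=b_io=o^2=0,$$
where $\delta_{ij}$ is here the Kronecker symbol. This product is associative. Indeed both ways of computing $a_ia_ja_k$ give $-e_{ijk}\,o$, and all other triple products of basis elements of positive degree are zero.

Let $\int$ be the coefficient of $o$. The pairing is the intersection form of a surface of genus $g$. Therefore
$$\delta=o\otimes1+1\otimes o+\sum_i(b_i\otimes a_i-a_i\otimes b_i),\qquad \psi=(2g-2)\,o,$$
and ${\rm ev}(\kappa_a)=0$ for $a\ge1$. From now on ev refers to this algebra, and $I_n\subset T_n$ denotes its kernel. The ideals $I_n$ are stable under permutations, pull back and push down.

**Proposition 1.4.** *A cohomological relation $\tau\in T_n$ which is invariant under $\mathfrak S_n$ belongs to $I_n$.*

*Proof.* Let $V$ be the $\mathbf Q$-span of our basis of $E$. Write ${\rm ev}(\tau)=\sum m\otimes v_m$, where $m$ runs over the monomials in the $e_I$ and $v_m\in V^{\otimes n}$ is symmetric in the graded sense.

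Give $a_i$, $b_i$, $o$, $e_{ijk}$ the weights $\epsilon_i$, $-\epsilon_i$, $0$, $\epsilon_i+\epsilon_j+\epsilon_k$ in $\mathbf Z^g$. The structure of $E$ is homogeneous, so ${\rm ev}(\tau)$ has weight $0$. Since the $a_i$ and $b_i$ are odd, the weights of the graded symmetric powers of $V$ have their coordinates in $\{-1,0,1\}$. Hence $v_m=0$ unless the triples occurring in $m$ are pairwise disjoint.

Fix $j$ disjoint triples, and let $\bar E$ be the quotient of $E$ by all the other $e_I$. It suffices to realize $\bar E$ as the cohomology of a surface bundle over $(S^1)^j$.

Suppose first that $g=3$ and $j=1$. Let $\varphi$ be a diffeomorphism of the surface which is the identity on a disk and acts trivially on homology, and let $M\to S^1$ be its mapping torus. The centre of the disk gives a section. Let $o$ be its class, and lift $a_i,b_i$ to classes in $H^1(M)$ which vanish on it. The triple cup product of these classes is the Johnson invariant of $\varphi$, which can be any integral alternating $3$-form [Jo]. Choose $\varphi$ so that $a_1a_2a_3=-e\,o$, where $e$ generates $H^1(S^1)$, and so that the other triple products are zero. By Poincaré duality $H^*(M)\cong E$.

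In general, build the surface by attaching to a sphere $j$ pieces of genus $3$ and one piece of genus $g-3j$. Copies of $\varphi$ on the first $j$ pieces commute, and define a bundle $X\to(S^1)^j$. Collapsing the complement of a piece gives a map from $X$ to $M$, or to a surface of genus $g-3j$. The classes $a_i,b_i$ pulled back from different pieces have disjoint supports, so their products vanish. The pull backs of the classes $o$ are all dual to a constant section through a point of the sphere. By Leray–Hirsch, $H^*(X)\cong\bar E$. ∎

**(1.5)** We think of $E^2$ as the cohomology of a family of surfaces $C\times C$. Consider the even elements
$$\alpha=\sum_{i=1}^{[g/2]}(a_{2i-1}\otimes a_{2i}-a_{2i}\otimes a_{2i-1})\in E^2,\qquad c=\int\alpha^3\in\Lambda .$$
For $\tau\in T_{2k}$ we put $\langle\tau\rangle=\int{\rm ev}(\tau)\,\alpha^{\otimes k}$. This vanishes on $I_{2k}$, and is multiplicative for exterior products.

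**Lemma 1.6.** *We have $\alpha\psi_1=\alpha\psi_2=\alpha^4=0$ and $\int\alpha=\int\alpha^2=0$. Moreover $c^p\ne0$ whenever $2p\le\binom{g-1}{3}$.*

*Proof.* The first assertions follow from the multiplication table. Write $\alpha=\sum A_{ij}\,a_i\otimes a_j$, where $A$ is skew-symmetric and invertible, of size $2[g/2]\ge g-1$. Then $c=\pm\,6\sum_{I,J}\det(A_{IJ})\,e_Ie_J$. The matrix $\bigwedge^3A$ is again skew-symmetric and invertible, so $c$ is a $2$-form of rank $\binom{2[g/2]}{3}$. ∎

## 2. Pixton's relations

**(2.1)** Let $\mathcal S_{g,n}$ be the strata algebra of $\overline{\mathcal M}_{g,n}$, spanned by stable graphs decorated with $\kappa$ and $\psi$ classes. For $A\in\{0,1\}^n$, an element $R^d_{g,A}\in\mathcal S_{g,n}$ of degree $d$ is defined in [PPZ]. Write $|A|$ for the sum of the entries of $A$. We call $R^d_{g,A}$ *basic* if $3d>g-1+|A|$; it then vanishes in cohomology.

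All of Pixton's relations are obtained from the basic ones by multiplying by elements of the strata algebras and pushing down under forgetful and gluing maps ([PPZ], §3.5). For a gluing map, the class on the other factor is arbitrary. Pixton's relations on $\mathcal M^{\rm rt}_{g,n}$ are then obtained by discarding the graphs with no vertex of genus $g$.

Up to normalization, the $R^d_{g,A}$ are the graded parts of a cohomological field theory with unit, given by an $R$-matrix action on a topological theory ([PPZ], §§2–3). The verification of the axioms for this graph sum is formal, and gives the following properties in the strata algebra.

(i) $R^d_{g,A}$ is invariant under the permutations which preserve $A$. If an entry of $A$ is $0$, it is the pull back of the element obtained by omitting that entry.

(ii) Its pull back under a separating gluing map is a linear combination of elements $R^{d'}_{g',A'}\otimes R^{d''}_{g'',A''}$ with $d'+d''=d$ and $|A'|+|A''|=|A|+1$.

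If $R^d_{g,A}$ is basic, then so is at least one factor of each term in (ii).

**(2.2)** Let $\rho:\mathcal M_{g,n}^{\rm rt}\to\mathcal C_g^n$ be the contraction of the rational tails. The usual rules for computing with strata define a linear map $\rho_*:\mathcal S_{g,n}\to T_n$, which is zero on the graphs with no vertex of genus $g$. They also give an expression $\rho^*\tau\in\mathcal S_{g,n}$ for each polynomial $\tau$ in the generators of $T_n$. The algebra $\mathcal S_{g,n}$ is spanned by the $\rho^*\tau$ and by the boundary classes. We have:

- $\rho_*1=1$ and $\rho_*(\rho^*\tau\cdot x)=\tau\cdot\rho_*x$;
- $\rho_*$ commutes with pull back and push down under the forgetful maps;
- if $\xi$ is the map which glues a rational tail, then $\rho_*\xi_*(x\otimes y)$ is $\int y$ times the push down of $\rho_*x$ under the corresponding diagonal embedding.

These identities hold in $T_n$, and not only in the Chow ring. Indeed, once the graphs are fixed, both sides depend on $g$ only through $\kappa_0$, polynomially, and they agree for large $g$ by (1.1). Note that push down under a diagonal embedding is a pull back followed by multiplication by diagonals, so it preserves the ideals $I_n$.

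**Proposition 2.3.** *If $x\in\mathcal S_{g,n}$ is a Pixton relation, then $\rho_*x\in I_n$.*

*Proof.* Let $J_n$ be the ideal of those $x$ such that $\rho_*(xy)\in I_n$ for all $y\in\mathcal S_{g,n}$. By (2.2) and the projection formula, the system $(J_n)$ is stable under push down by the forgetful maps and by the maps $\xi$. It contains $\xi_*(x\otimes y)$ whenever $y$ is a relation in genus $0$, and it contains the images of all other gluing maps. It remains to see that it contains each basic element $x=R^d_{g,A}$. We use induction on $n$.

By (i) and (2.2), $\rho_*x$ is the pull back of a symmetric cohomological relation. Proposition 1.4 gives $\rho_*x\in I_n$, hence $\rho_*(x\cdot\rho^*\tau)\in I_n$ for all $\tau$. For a boundary class $\xi_*y$ we have $x\cdot\xi_*y=\xi_*(\xi^*x\cdot y)$. By (ii), each term of $\xi^*x$ has a basic factor, either in genus $0$, or in genus $g$ with fewer than $n$ points. So $x\cdot\xi_*y\in J_n$, and therefore $x\in J_n$. ∎

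## 3. Stable pairs on the square of a curve

**(3.1)** Let $B$ be a smooth connected quasi-projective variety, and $C\to B$ a smooth projective family of curves of genus $g$. All products, Hilbert schemes and Picard schemes are taken over $B$. A cycle class on a $B$-scheme is *negligible* if it is supported over a closed subset of $B$ of codimension $\ge g-1$. In §3 and §4 we assume that $C\to B$ has a section.

Put $S=C\times C$, with projection $f:S\to B$. Let $\omega$ be its relative canonical bundle and $K=c_1(\omega)$. On each fibre we have $K^2=8(g-1)^2$, $h^1(\mathcal O)=2g$ and $h^2(\mathcal O)=g^2$.

Let $P\to B$ be the linear system $|3K|$, and $H=c_1(\mathcal O_P(1))$. It is a projective bundle of relative dimension $r=25(g-1)^2-1$, and its members have arithmetic genus $h=6K^2+1$. We fix the integers
$$N=2K^2+4,\qquad n=2N-5,\qquad k=3N ,$$
so that
$$N\le r,\qquad h-1=3N-12,\qquad n-2K^2=N-1 .$$

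**Lemma 3.2.** *Let $D,D'$ be nonzero effective divisors on a fibre of $S$, whose sum is a canonical divisor. Then $D\cdot D'\ge2g-2$.*

*Proof.* Put $d=2g-2$, and let $a,b\in[0,d]$ be the degrees of $D$ on the fibres of the two projections. The pair $(a,b)$ is neither $(0,0)$ nor $(d,d)$. The Hodge index theorem gives $D^2\le2ab$, so
$$D\cdot D'\ge a(d-b)+b(d-a).$$
If $0<a<d$, the right-hand side is at least $(d-b)+b=d$. If $a=0$ it is $bd$, and if $a=d$ it is $d(d-b)$; in both cases it is at least $d$. ∎

**(3.3)** A *stable pair with $m$ sections* on a fibre of $S$ is a map $\mathcal O^m\to F$ with finite cokernel, where $F$ is zero or pure of dimension $1$. Those with a given Hilbert polynomial form an algebraic space proper over $B$; they are the quotient husks of [Ko].

Let $\mathbf Q_m$ be the derived moduli space of these pairs. It is open in the total space of $R\Gamma(F)^m$ over the derived stack of sheaves. Its tangent complex over $B$ is thus an extension of $R{\rm Hom}(F,F)[1]$ by $R\Gamma(F)^m$. Hence $\mathbf Q_m$ is quasi-smooth, and since $H^2(F)=0$ its obstruction space maps onto ${\rm Ext}^2(F,F)$.

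Let $\mathbf{Pic}$ be the derived Picard scheme of $S$, rigidified along a section. It is quasi-smooth over $B$, with tangent space $H^1(\mathcal O)$ and obstruction space $H^2(\mathcal O)$. The derivative of $\det:\mathbf Q_m\to\mathbf{Pic}$ is given by the trace [STV]. The trace ${\rm Ext}^2(F,F)\to H^2(\mathcal O)$ is dual to the multiplication map $H^0(\omega)\to{\rm Hom}(F,F\otimes\omega)$. Therefore:

$(*)$ *The morphism $\det$ is quasi-smooth at every pair whose sheaf $F$ is annihilated by no nonzero $\theta\in H^0(\omega)$.*

If $\theta F=0$, the support cycle of $F$ is at most $m\,{\rm div}(\theta)$. Let $Q\subset\mathbf Q_2$ be the part of the derived fibre $\det^{-1}(\omega^3)$ on which $\chi(F)=1-h+n$. By $(*)$ it is quasi-smooth, and it is proper over $B$. (Fixing the determinant in this way gives the reduced virtual class; compare [KT].) Taking the Fitting support of $F$ maps the underlying space of $Q$ to $P$, and we still denote by $H$ the pull back of $H$.

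**(3.4)** Stable pairs with one section correspond, in families, to pairs $Z\subset D$, where $D$ is an effective divisor and $Z$ a finite subscheme ([PT], Appendix B). The correspondence identifies the derived dual of the complex $\mathcal O\to F$ with $I_Z(D)$. Thus in K-theory
$$F=\mathcal O-I_Z(D)^\vee,\qquad{\rm ch}_1F=D,\qquad {\rm ch}_2F=[Z]-\tfrac12D^2 .$$
Write $\chi(\ ,\ )$ for $Rf_*R\mathcal Hom$, and $M^{[m]}$ for the tautological bundle on the Hilbert scheme $S^{[m]}$ attached to a line bundle $M$. If $Z$ has length $m$, the tangent complex of $\mathbf Q_1$ has class
$$\chi(F)-\chi(F,F)=\chi(I_Z(D))-\chi(I_Z,I_Z)=\chi(\mathcal O_D(D))+T_{S^{[m]}}-\mathcal O(D)^{[m]} .$$
We denote by $\mathbf H\subset\mathbf Q_1$ the derived scheme of divisors, where $Z=\varnothing$. Its virtual dimension over $B$ is $\frac12D(D-K)$.

Call $D$ *special* if $H^0(\omega(-D))\ne0$. Let $W$ be the derived fibre over $\omega^3$ of the map $\mathbf H\times\mathbf H\to\mathbf{Pic}$ given by $(D_1,D_2)\mapsto\mathcal O(D_1+D_2)$. At each point of $W$, one of the $D_i$ satisfies $K\cdot D_i>K^2$ and so is not special. By $(*)$, $W$ is quasi-smooth.

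**(3.5)** Let $\mathbf G_m$ act on $Q$ through its action on $\mathcal O^2$ with opposite weights. We write $\pm t/2$ for the equivariant Chern classes of the two summands. The fixed pairs are the direct sums of two pairs $\mathcal O\to F_i$. So the fixed locus is the disjoint union of the subschemes
$$X=\{Z_1\subset D_1,\ Z_2\subset D_2\}\subset W_0\times S^{[n_1]}\times S^{[n_2]},$$
where $W_0$ is a connected component of $W$ and $n_1+n_2=n-D_1\cdot D_2$.

The scheme $X$ is the zero locus of a section of $\mathcal O(D_1)^{[n_1]}\oplus\mathcal O(D_2)^{[n_2]}$. By (3.4), its obstruction theory as a zero locus has the same class in K-theory as the fixed part of the obstruction theory of $Q$. A virtual class on a quasi-projective scheme depends only on this class [S]. Hence the push down of $[X]^{\rm vir}$ is
$$c_{n_1}\big(\mathcal O(D_1)^{[n_1]}\big)\,c_{n_2}\big(\mathcal O(D_2)^{[n_2]}\big)\cap\big[W_0\times S^{[n_1]}\times S^{[n_2]}\big]^{\rm vir}.$$
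The virtual normal bundle of $X$ is
$$\mathcal N=\big(\chi(F_1)-\chi(F_2,F_1)\big)e^{t}+\big(\chi(F_2)-\chi(F_1,F_2)\big)e^{-t}.$$
By (3.4) its class extends to $W_0\times S^{[n_1]}\times S^{[n_2]}$.

Let $\mathbf F_j$ be the universal sheaf, pulled back to $Q\times S^k$ through the $j$-th copy of $S$. Put
$$\Phi=H^{r-N}\prod_{j=1}^k{\rm ch}_2\mathbf F_j .$$
The push down of $\Phi\cap[Q\times S^k]^{\rm vir}$ to $S^k$ is a polynomial in $t$. We call *contribution* of $X$ the coefficient of $t^{-2}$ in the push down of $\Phi\,e(\mathcal N)^{-1}\cap[X\times S^k]^{\rm vir}$. Since $Q$ has virtual dimension $r+2n+1-h$ over $B$, this is a class in $CH^{4N}(S^k)$. The virtual localization formula ([GP], [CKL]) shows that *the sum of all the contributions is zero.*

We call $W_0$ *principal* if $D_1$ or $D_2$ is zero. There are two such components, both isomorphic to $P$ with its fundamental class. We call $W_0$ *canonical* if $\mathcal O(D_1)$ or $\mathcal O(D_2)$ lies in $\omega\otimes{\rm Pic}^0$. This is an open and closed subscheme of the Picard scheme, smooth over $B$.

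**Proposition 3.6.** *If $W_0$ is neither principal nor canonical, then $[W_0]^{\rm vir}$ is negligible. Hence so are the corresponding contributions.*

*Proof.* We may assume $K\cdot D_1\ge K\cdot D_2$, so that $D_1$ is nowhere special. A virtual pull back [M] takes virtual classes to virtual classes, and preserves supports over $B$.

Suppose that $D_2$ is nowhere special on $W_0$. By $(*)$, the map $W_0\to\mathbf{Pic}$ given by $D_2$ is quasi-smooth. The virtual class of $\mathbf{Pic}$ has dimension $\dim B+2g-g^2\le\dim B-(g-1)$, so it is negligible.

Otherwise, at some point of $W_0$ there is an effective divisor $D'$ such that $D_2+D'$ is canonical. Both $D_2$ and $D'$ are nonzero, by our hypothesis on $W_0$. Lemma 3.2 gives $\frac12D_2(D_2-K)\le-(g-1)$, so the corresponding component of $\mathbf H$ has a negligible virtual class. The projection from $W_0$ to this component is quasi-smooth by $(*)$. ∎

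**(3.7)** Let $\mathbf H_K\subset\mathbf H$ be the inverse image of $\omega\otimes{\rm Pic}^0$. It is proper over $B$, of virtual relative dimension $0$. The degree $\varepsilon$ of its virtual class on a fibre depends only on $g$, by deformation invariance. Let $W_K\subset W$ be the part where $D_2\in\mathbf H_K$. Let $U\to B$ be the complement of the zero section in the vector bundle $f_*\omega$, and $\theta$ the tautological $2$-form over $U$.

**Proposition 3.8.** *After base change to $U$, the class $[W_K]^{\rm vir}$ is $\varepsilon$ times the fundamental class of the projective bundle $\{D_1\in|2K|,\ D_2={\rm div}(\theta)\}$.*

*Proof.* We work over $U$. The scheme $\omega\otimes{\rm Pic}^0$ is smooth over $U$, so along it the absolute obstruction sheaf of $\mathbf{Pic}$ equals the relative one, namely $R^2f_*\mathcal O$. The derivative of $\det$, followed by the pairing with $\theta$, therefore maps the absolute obstruction sheaf of $\mathbf H_K$ to $\mathcal O$. As in (3.3), this map vanishes at $D$ only if $D\le{\rm div}(\theta)$, that is, only if $D={\rm div}(\theta)$.

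By the theorem of Kiem and Li [KL], the virtual class is supported on the vanishing locus of any such map. Thus $[\mathbf H_K]^{\rm vir}$ is supported on the section ${\rm div}(\theta)$. For dimension reasons it is $\varepsilon$ times the class of that section.

Now pull back under the quasi-smooth projection $W_K\to\mathbf H_K$. The derived fibre over our section is the projective bundle $|2K|$, because $\omega^2$ has no higher cohomology. ∎

## 4. Integrals over Hilbert schemes

**(4.1)** We recall the recursion of Ellingsrud, Göttsche and Lehn ([EGL], §§1–3). Let $S^{[m,m+1]}$ be the scheme of nested subschemes $Z\subset Z'$, and $\mathcal L$ the line bundle with fibre $I_Z/I_{Z'}$. Then:

- the map $S^{[m,m+1]}\to S^{[m+1]}$ is generically finite of degree $m+1$;
- on $S^{[m,m+1]}\times S$ we have $\mathcal O_{Z'}=\mathcal O_Z+\mathcal L\otimes\mathcal O_\Delta$ in K-theory, where $\Delta$ is the graph of the extra point;
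- the map $S^{[m,m+1]}=\mathbf P(I_Z)\to S^{[m]}\times S$ sends $c_1(\mathcal L)^i$ to $(-1)^ic_i(\mathcal O_Z)$.

The second fact comes from an exact sequence, and the third from a two-term resolution of $I_Z$. So they hold over $B$, in Chow groups, and equivariantly.

Let $P'$ be one of the projective bundles $|3K|$ or $|2K|$; we denote its hyperplane class by $H$ in both cases. Let $\Theta$ be a class on $P'\times S^{[n_1]}\times S^{[n_2]}$ which is a polynomial in $H$ and in Chern classes of complexes $Rf_*\mathcal G$. Here $\mathcal G$ is a derived tensor product of the $\mathcal O_{Z_i}$, their duals, and powers of $\omega$ and $\mathcal O(1)$. Let $\eta_j$ be a polynomial in $H$, $t$ and the class $K$ of the $j$-th factor of $S^k$.

We remove the points one at a time, as in [EGL]. We find that the push down to $P'\times S^k$ of
$$\Theta\cdot\prod_{j=1}^k\big([Z_1]_j+[Z_2]_j+\eta_j\big)$$
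equals the push down from $P'\times S^{n_1+n_2}\times S^k$ of
$$\Theta'\cdot\prod_{j=1}^k\Big(\sum_{i=1}^{n_1+n_2}\Delta^S_{ij}+\eta_j\Big).$$
Here $\Delta^S$ is the diagonal of $S$, a product of two diagonals of $C$, and $\Theta'$ is a polynomial in $H$ with coefficients in $T_{2(n_1+n_2)}$.

Next we push down along $P'\to B$. This replaces the powers of $H$ by Segre classes, which are polynomials in the $\kappa_a$ by the Grothendieck–Riemann–Roch theorem. The outcome is an element of $T_{2k}[t]$ which does not depend on the family $C\to B$.

By Lemma 1.6 and (1.3), the operation $\langle\ \rangle$ acts on this expression as follows:

- it deletes the $\eta_j$;
- it replaces each sum $\sum_i\Delta_{ij}^S$ by $\sigma=\alpha_1+\dots+\alpha_{n_1+n_2}$, where $\alpha_i$ is $\alpha$ in the $i$-th copy of $E^2$;
- it sets the $\kappa_a$, $a\geq 1$, equal to $0$, and extracts the coefficient of $H^{\dim(P'/B)}$.

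**Proposition 4.2.** *There is an element $R_{\rm can}\in T_{2k}$ of degree $4N$, independent of the family and with $\langle R_{\rm can}\rangle=0$, which equals the sum of the canonical contributions up to a negligible class.*

*Proof.* By symmetry it suffices to treat $W_K$. Over $U$, Proposition 3.8 and (3.5) express its contributions as integrals of the type (4.1), with $\mathcal O(D_1)=\omega^2(1)$ and $\mathcal O(D_2)=\omega$. We use these expressions to define $R_{\rm can}$. The kernel of $CH(S^k)\to CH(S^k\times U)$ consists of the multiples of $c_{g^2}(f_*\omega)$, which are negligible.

On these components $n_1+n_2=n-2K^2=N-1$. Since $\alpha^4=0$, we get $\sigma^{3N}=0$, hence $\langle R_{\rm can}\rangle=0$. ∎

**(4.3)** Consider now the principal component where $D_2=0$. There $n_1=n$ and $n_2=0$. Put $M=\mathcal O(D_1)$ and $D=c_1(M)=3K+H$. By (3.4) and Serre duality,
$$\chi(F_1)=\chi(\mathcal O_{D_1})+\big((M\otimes\omega)^{[n]}\big)^\vee .$$
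The first term comes from $P$ and has rank $1-h$. Apart from it and $\Phi$, the integrand is
$$\Theta_n=\frac{c_n(M^{[n]})}{e\big(((M\otimes\omega)^{[n]})^\vee e^t\big)} .$$

Under the recursion (4.1), the $i$-th point contributes the factor $(\ell_i+D)/(t-\ell_i-K-D)$, where $\ell_i=c_1(\mathcal L_i)$ and $D,K$ are taken at that point. The powers of $\ell_i$ are then replaced, up to sign, by the graded parts of $\prod_{j<i}c(\mathcal L_j\otimes\mathcal O_{\Delta_{ij}})$. Each factor of this product is $1$ plus a multiple of $\Delta^S_{ij}$.

Expanding, we get a sum over graphs on $[1,n]$, in which each term is a product over the connected components of the graph. Therefore
$$\Theta'_n=\frac1{n!}\sum_{\mathcal P}\ \prod_{I\in\mathcal P}\Delta_I^S\ w_{|I|}(D,K,c_2).$$
Here $\mathcal P$ runs over the partitions of the set $[1,n]$, $\Delta_I^S$ is the diagonal on which the points indexed by $I$ coincide, and $c_2=c_2(T_{S/B})$. The $w_m$ are universal power series with coefficients in $\mathbf Q[t^{-1}]$. If $t$ is given degree $1$, then $w_m$ is homogeneous of degree $2-2m$.

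**Lemma 4.4.** *We have*
$$w_m=D\,\big(u_m\,t^{1-2m}+v_m\,(K+D)\,t^{-2m}+\cdots\big),$$
*where the dots stand for terms of degree $\ge2$ in $D,K,c_2$, and*
$$\sum_{m\ge1}m^3u_m\frac{q^m}{m!}=\frac{q(1+2q)}{(1+4q)^{3/2}},\qquad\sum_{m\ge1}v_m\frac{q^m}{m!}=\frac14\log(1+4q).$$

*Proof.* Set $t=1$. We apply (4.3) equivariantly to the plane $\mathbf A^2$ with tangent weights $x,y$, taking for $M$ an arbitrary character. With integrals defined by localization, we get
$$Z:=\sum_m q^m\int_{(\mathbf A^2)^{[m]}}\Theta_m=\exp\Big(\frac1{xy}\sum_{m\ge1}w_m\frac{q^m}{m!}\Big).$$
If $M$ is trivial, then $M^{[m]}$ has a nowhere vanishing invariant section for $m>0$, so $Z=1$. Hence $D$ divides $w_m$.

Now let $M$ be the line bundle of the axis with normal weight $x$, so that $D=x$ and $K+D=-y$. This specialization determines the terms of degree $\le1$ in $w_m/D$. The class $c_m(M^{[m]})$ is that of the Hilbert scheme of the axis. On that scheme, $((M\otimes\omega)^{[m]})^\vee$ is the tangent bundle, whose weights are $y,2y,\dots,my$. Thus
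$$Z=\sum_m\frac{q^m}{m!\,y^m\,(1+y)\cdots(1+my)} .$$
This does not depend on $x$, which gives the stated form of $w_m$.

Put $\partial=q\,d/dq$. We have $y\partial(1+y\partial)Z=qZ$. So $Y=y\,\partial\log Z$ satisfies $Y+Y^2+y\,\partial Y=q$. Writing $Y=Y_0+yY_1+\cdots$, we find
$$1+2Y_0=(1+4q)^{1/2},\qquad Y_1=-\frac{q}{1+4q}.$$
Since $Y_0=\sum m\,u_mq^m/m!$ and $Y_1=-\sum m\,v_mq^m/m!$, the lemma follows. ∎

Let $R_{\rm pr}\in T_{2k}$ be the expression for the contribution of this principal component given by (4.1) and (4.3). The other principal component is obtained by changing $t$ into $-t$. Since we take the coefficient of $t^{-2}$, it has the same contribution.

**Proposition 4.5.** *We have*
$$\langle R_{\rm pr}\rangle=\frac{(3N)!}{6^N\,N!}\binom N5(-2)^{N-5}\,c^N .$$

*Proof.* By (4.3),
$$\sum_mq^m\int e^{\sigma}\,\Theta'_m=\exp\Big(\sum_{m\ge1}\frac{q^m}{m!}\int e^{m\alpha}\,w_m\Big),$$
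where the last integral is taken on $E^2$. Lemma 1.6 gives
$$\int e^{m\alpha}\,w_m=\int w_m+\frac{m^3}6\,c\ w_m(H,0,0).$$
We need the part of degree $3N$ in $\alpha$, so the second summand must be used exactly $N$ times.

That summand is divisible by $H$. On the other hand $\Phi$ contains the factor $H^{r-N}$, and we extract the coefficient of $H^r$. We may therefore replace $w_m(H,0,0)$ by $u_mt^{1-2m}H$, and put $H=0$ in all the other factors. Then $\int w_m$ becomes $12K^2v_mt^{-2m}=(2h-2)v_mt^{-2m}$. The inverse Euler class of $\chi(\mathcal O_{D_1})e^t$ becomes $t^{h-1}$.

By Lemma 4.4, the result is $\frac{(3N)!}{6^NN!}\,c^N\,t^{\,h-1+N-2n}$ times the coefficient of $q^n$ in
$$q^N(1+2q)^N(1+4q)^{(h-1-3N)/2}.$$
By (3.1) the exponent of $t$ is $-2$, and this coefficient is that of $q^{N-5}$ in
$$\frac{(1+2q)^N}{(1+4q)^6}=\sum_j\binom Nj(-2q)^{N-j}(1+4q)^{j-6}.$$
The terms with $j\ge6$ are polynomials of degree $N-6$, and those with $j\le4$ are divisible by $q^{N-4}$. Only $j=5$ contributes, and it gives $\binom N5(-2)^{N-5}$. ∎

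## 5. Proof of the main result

Put $R=2R_{\rm pr}+R_{\rm can}$. This is an element of degree $4N$ of $T_{6N}$, and $\langle R\rangle$ is a nonzero rational multiple of $c^N$. We write $R^{\boxtimes p}\in T_{6Np}$ for its $p$-th power for the exterior product of cycles.

**Proposition 5.1.** *Let $C\to B$ be a family as in (3.1), with or without a section. The class of $R$ in $CH(C^{6N})$ is negligible. If $p(g-1)>\dim B$, then $R^{\boxtimes p}$ vanishes in $CH(C^{6Np})$.*

*Proof.* If there is a section, the first assertion follows from (3.5) and Propositions 3.6 and 4.2. In general a section exists over some smooth variety which is projective, surjective and generically finite over $B$, and we push down from there.

We prove the second assertion by induction on $p$. By the first assertion and resolution of singularities, $R=\sum_i\pi_{i*}z_i$. Here $\pi_i:B_i\to B$ is projective, $B_i$ is smooth of dimension at most $\dim B-(g-1)$, and $z_i$ is a class on $C^{6N}\times B_i$. If $p=1$ the sum is empty. If $p>1$, the induction hypothesis shows that $R^{\boxtimes(p-1)}$ vanishes over each $B_i$, and we conclude by the projection formula. ∎

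**(5.2)** *Proof of the theorem.* Apply Proposition 5.1 to the moduli space of curves with a level $3$ structure. It has dimension $3g-3$ and is a finite cover of $\mathcal M_g$. So $\tau=R^{\boxtimes4}$ vanishes in $CH^{16N}(\mathcal C_g^{24N})$.

On the other hand, $\langle\tau\rangle$ is a nonzero multiple of $c^{4N}$. With $x=g-1$, the inequality $8N\le\binom{g-1}3$ reads $x^2(x-771)+2x\ge192$. It holds for $g\ge772$. By Lemma 1.6, $\tau\notin I_{24N}$.

The system $(I_m)$ contains all symmetric relations (Proposition 1.4), and it is stable under the operations listed in a). This proves a).

For $m\ge24N$, let $\tau_m\in T_m$ be the pull back of $\tau$. We have ${\rm ev}(\tau_m)={\rm ev}(\tau)\otimes1\neq0$, so $\tau_m\notin I_m$. The element $\rho^*\tau_m$ vanishes in $CH(\mathcal M_{g,m}^{\rm rt})$, and $\rho_*\rho^*\tau_m=\tau_m$. By Proposition 2.3 it is not a Pixton relation, even modulo the graphs with no vertex of genus $g$. This proves b). ∎

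**(5.3)** Taking for $B$ a point, we see that $R$ itself vanishes on $C^{6N}$ for every curve $C$ of genus $g$. If $g\ge196$ we have $2N\le\binom{g-1}3$, so $R\notin I_{6N}$. The ideals $I_m$ contain the classes $\kappa_a$ ($a\geq1$) and $\psi_i^2$, which vanish trivially for a fixed curve. Hence this relation on $C^{6N}$ does not follow from these classes and Pixton's relations. For the tautological ring of the powers of a fixed curve, see [D].

**(5.4)** We do not know whether $\rho^*\tau$ can be completed by tautological boundary terms to a relation on $\overline{\mathcal M}_{g,24N}$. By Proposition 2.3, any such completion would contradict Pixton's conjecture for stable curves. Our method says nothing about the Faber–Zagier conjecture on $\mathcal M_g$, since the classes $\kappa_a$ vanish in $\Lambda$. Finally, the bound on $g$ is probably far from sharp, and it would be interesting to find the smallest genus in which a new relation appears.
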